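# Exact Hamming nearest neighbors in time $n^{2-1/c^{o(1)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer $n$ exact Hamming nearest neighbor queries on $n$ points in dimension $c\log n$ in deterministic time $n^{2-1/c^{o(1)}}$. The previous bounds were $n^{2-1/\tilde O(\sqrt c)}$ with randomization and $n^{2-1/\tilde O(c)}$ without it. The algorithm also gives a superpolylogarithmic speedup in every polylogarithmic dimension. The main new tool combines low-rank matrices over several different moduli.

## 1. Introduction

In the *batch Hamming nearest neighbor* problem we are given $n$ database points and $n$ queries in $\{0,1\}^d$, where $d=c\log n$. We must find a closest database point for every query. The known running times have the form $n^{2-\delta(c)}$.

| Source | $1/\delta(c)$ | Type |
|---|---|---|
| Alman and Williams [AW15] | $O(c\log^2c)$ | randomized |
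| Alman, Chan and Williams [ACW16] | $O(c\log^2c)$ | deterministic |
| Alman, Chan and Williams [ACW16] | $O(\sqrt c\,\log^{3/2}c)$ | randomized |
| **This paper** | $c^{o(1)}$ | deterministic |

To my knowledge, the powers of $c$ in [ACW16] had not been improved. Its randomized bound applies only in dimension $o(\log^3n)$. For $(1+\varepsilon)$-approximate neighbors, the best bound I know is $n^{2-\Omega(\varepsilon^{1/3}/\log^{2/3}(1/\varepsilon))}$ [ACW20], which refines [ACW16] by a logarithmic factor in the exponent.

**Theorem 1.** For every integer $h\ge2$ there are a constant $\gamma_h\ge 2^{-h^{O(h)}}$ and a deterministic algorithm with the following behavior. The input is $n$ database points and $n$ queries in $\{0,1\}^d$, where $d=c\log n$ and $c\ge2$ may depend on $n$. For every query and every $r\in\{0,\dots,d\}$, the algorithm counts the database points at distance exactly $r$, and finds one if there is one. Its running time is
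$$O_h\!\left(n^{\,2-\gamma_h/(c^{1/h}\log^2c)}\cdot d^{O(1)}\right).$$
The same holds with inner product in place of distance.

This covers exact nearest and farthest neighbors, and maximum and minimum inner product.

**Corollary 2.**

1. For every sufficiently large constant $c$, the problem of Theorem 1 takes time $O(n^{2-\delta(c)})$, where $\delta(c)=c^{-O(\log\log\log c/\log\log c)}$.
2. For all constants $A,\xi>0$, it takes time $O(n^2/2^{(\log n)^{1-\xi}})$ in dimension $d\le\log^An$.
3. For every $\xi>0$ there is $\gamma>0$ such that, for all $d$ and $0<\varepsilon\le1$, batch $(1+\varepsilon)$-approximate Hamming nearest neighbors can be found with high probability in time $(nd+n^{2-\gamma\varepsilon^{\xi}})\cdot\mathrm{poly}(\log(nd)/\varepsilon)$.

The saving $\delta(c)$ still tends to zero. A saving independent of $c$ would refute the Orthogonal Vectors conjecture, by the reduction in [AW15].

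### Method and credit

We test whether $\langle x,y\rangle=r$ using congruences modulo $h$ primes of size about $c^{1/h}$, together with one low-degree polynomial. The $0/1$ matrix of a congruence modulo $p$ has low rank modulo a power of $p$. This is modulus amplification, as used by Beigel and Tarui [BT94] and, for counting orthogonal pairs, by Chan and Williams [CW16].

The difficulty is to combine different moduli. The classical method [BT94] lifts each matrix to the integers and takes nested remainders. The lifted entries can be as large as the rank, and the next modulus must exceed them. The costs of the primes therefore multiply, and nothing is gained over using one large prime.

Theorem 6 removes this obstacle by providing lifts whose entries are much smaller than the rank. These lifts need not have low rank, but sums of their products can still be computed quickly. It has two ingredients.

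* **Lemma 4** decomposes a thin matrix product into very few simple terms. It adapts the idea behind the thin matrix product algorithm of Alman and Vassilevska Williams [AV26], which is built on an identity of Schönhage [Sch81]. We need a different range of parameters and prove it from scratch.
* **Lemma 5** evaluates hyperclique sums faster than brute force. Qualitatively this is due to Fischer [Fis26]; see also [ALPPW26, CIMY26]. We give a short proof with an explicit exponent. Like Fischer's, it inducts on the arity and evaluates the terms of a signed sum in different orders.

### Conventions

Logarithms are to base 2, and $[m]=\{1,\dots,m\}$. We write $v_{-j}$ for the tuple $v$ without its $j$th entry, and $\circ$ for the entrywise product. We use a word RAM with $O(\log n)$-bit words. In the proofs, $\tilde O$ hides a fixed power of a logarithm. Constant factors in running times may depend on the fixed parameters $h,H,k$.

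A matrix has *width $D$* if it is given as $XY^{\mathsf T}$, where $X$ and $Y$ have $D$ columns.

We use one nontrivial result without proof.

**Coppersmith's theorem** ([Cop82]; see [ACW16, Lemma 2.1]). Over any field, an $N\times N^{0.17}$ matrix can be multiplied by an $N^{0.17}\times N$ matrix in $\tilde O(N^2)$ operations.

By Chinese remaindering and cutting into blocks, an $N_1\times N_2$ integer matrix of width at most $\min(N_1,N_2)^{0.17}$ can be written out in time $\tilde O(N_1N_2)$, provided its factors have polynomially bounded entries.

## 2. An identity on lines

Fix integers $k,a,L\ge2$, and let $U=\mathbb Z_a^k$.

A *point* is a $k\times L$ array over $\mathbb Z_a$. A *line* is a tuple $\lambda=(\ell,v_1,\dots,v_k)$, with *direction* $\ell\in[L]$ and each $v_j\in\mathbb Z_a^{L-1}$. For $u\in U$, the point $\lambda[u]$ is obtained from the array with rows $v_1,\dots,v_k$ by inserting $u$ as column $\ell$. Every point lies on exactly one line of each direction.

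Let $f_1(\lambda,u),\dots,f_k(\lambda,u)$ be arrays over a commutative ring such that **$f_j$ does not depend on $v_j$**. Define
$$\Phi_j(z)=\sum_{(\lambda,u):\ \lambda[u]=z}f_j(\lambda,u),\qquad R_j(\lambda,u)=\Phi_j(\lambda[u])-f_j(\lambda,u).$$
Both are linear in $f_j$.

**Lemma 3.** The value $R_j(\lambda,u)$ does not depend on $u_j$. Moreover, for every line $\lambda$,
$$\sum_{u}\prod_{j=1}^k f_j(\lambda,u)=\sum_u\prod_{j=1}^k\Phi_j(\lambda[u])-\sum_{\tau=1}^k\sum_u R_\tau(\lambda,u)\prod_{j<\tau}f_j(\lambda,u)\prod_{j>\tau}\Phi_j(\lambda[u]).\tag{1}$$

*Proof.* Let $\lambda$ have direction $\ell$, and put $z=\lambda[u]$, so that $u_j=z_{j,\ell}$. Then $R_j(\lambda,u)$ is the sum of $f_j(\lambda',u')$ over the pairs with $\lambda'[u']=z$ whose direction is not $\ell$. In each such pair, the entry $z_{j,\ell}$ is part of $v'_j$, which $f_j$ ignores. This proves the first claim.

Identity (1) is the telescoping expansion of $\prod_j\Phi_j-\prod_jf_j$, summed over $u$. ∎

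Sections 3 and 4 use this lemma with different choices of $k,a,L$.

## 3. Decomposing a thin product

Let $X$ and $Y$ be matrices of indeterminates with $D$ columns and with row sets $\mathcal R$ and $\mathcal C$. We call $\mathcal R\times\mathcal C$ the *tile*. An *$S$-decomposition for width $D$* is an identity
$$(XY^{\mathsf T})(w)=\sum_{\rho}G_{\rho,w}(X,Y)\qquad\text{for all }w\in\mathcal R\times\mathcal C,$$
in which the $G_{\rho,w}$ are integer bilinear forms and each *term* $\rho$ is of one of two kinds.

* **Shared.** The tile has a partition $\Pi_\rho$ into blocks of size exactly $S$, and the form $G_{\rho,w}$ is the same for all $w$ in a block. The blocks need not be rectangles.
* **Split.** For every $w$ we have $G_{\rho,w}(X,Y)=\phi_{\rho,w}(X)\,\psi_{\rho,w}(Y)$, where $\phi_{\rho,w}$ and $\psi_{\rho,w}$ are integer linear forms.

In the next lemma, the number of terms is independent of $L$ and only logarithmic in $D$.

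**Lemma 4.** Let $L\ge2$, $t\ge1$ and $s\ge16$ be integers, and put $S=L^t$ and $D=2^{st}$. There is an $S$-decomposition for width $D$ with at most $s2^{17t}$ terms. Its tile has sides at most $D^{10L}$ and size divisible by $S$. Its partitions, and its coefficients modulo any given integer, can be listed in $D^{O(L)}$ operations.

*Proof.* **Step 1: width 256.** Take $k=2$ and $a=16$ in Section 2. Let
$$\mathcal R_0=[L]\times\mathbb Z_{16}^{L-1},\qquad\mathcal C_0=\mathbb Z_{16}^{L-1}.$$
Identify the line $\lambda=(\ell,v_1,v_2)$ with the tile position in row $(\ell,v_2)$ and column $v_1$. Index the 256 columns of $X$ and $Y$ by $U$, and set $f_1(\lambda,u)=X((\ell,v_2),u)$ and $f_2(\lambda,u)=Y(v_1,u)$. Lemma 3 gives
$$(XY^{\mathsf T})(\lambda)=\sum_u\Phi_1(\lambda[u])\Phi_2(\lambda[u])-\sum_{u_2}R_1(\lambda,u_2)\Big(\sum_{u_1}\Phi_2(\lambda[u])\Big)-\sum_{u_1}\Big(\sum_{u_2}f_1(\lambda,u)\Big)R_2(\lambda,u_1).$$
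The right side has $256+32$ summands. Each is a linear form in $X$ times a linear form in $Y$.

Color each point by the sum of its columns, an element of $U$. Every line contains exactly one point of each color, so we may index the first 256 summands by color. For a fixed color, group the lines according to their point of that color. The groups have size $L$, and the summand is the same throughout each group. So these 256 terms are shared, with block size $L$.

**Step 2: width $2^{16t}$.** Take the tensor product of $2t$ copies of this identity. The new tile is $\mathcal R_1\times\mathcal C_1=\mathcal R_0^{2t}\times\mathcal C_0^{2t}$, and the width is $2^{16t}$. The terms are words of length $2t$ over the 288 terms of Step 1, so there are $288^{2t}\le2^{17t}$ of them. Each is still a product of two linear forms.

A word with at least $t$ shared letters is shared with block size $L^t=S$. To see this, take the product of the partitions in $t$ such coordinates with singleton partitions in the others. Declare all remaining words split. Their number is at most
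$$2^{2t}\cdot256^t\cdot32^t=2^{15t}.$$

**Step 3: induction on $s$.** We start at $s=15$ with a $1\times1$ tile and the $2^{15t}$ split terms of the ordinary inner product.

Let $s\ge16$, and let $\mathcal R'\times\mathcal C'$ be the tile for $s-1$. Put $\mathcal R=\mathcal R_1\times\mathcal R'$ and $\mathcal C=\mathcal C_1\times\mathcal C'$. Cut the $D$ columns into $2^{(s-16)t}$ groups of size $2^{16t}$. Let $X_{x',i}$ be the submatrix of $X$ on the rows $\mathcal R_1\times\{x'\}$ and the $i$th group of columns. Define $Y_{y',i}$ likewise.

For $w\in\mathcal R_1\times\mathcal C_1$ and $w'=(x',y')\in\mathcal R'\times\mathcal C'$, Step 2 gives
$$(XY^{\mathsf T})(w,w')=\sum_{\rho\text{ shared}}\Big(\sum_iG_{\rho,w}(X_{x',i},Y_{y',i})\Big)+\sum_{\rho\text{ split}}\sum_i\phi_{\rho,w}(X_{x',i})\,\psi_{\rho,w}(Y_{y',i}).$$
Each parenthesized sum is a single shared term, with blocks $B\times\{w'\}$ for $B\in\Pi_\rho$.

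The last double sum equals $(X^w(Y^w)^{\mathsf T})(w')$, where
$$X^w(x',(\rho,i))=\phi_{\rho,w}(X_{x',i}),\qquad Y^w(y',(\rho,i))=\psi_{\rho,w}(Y_{y',i}).$$
These matrices are linear in $X$ and in $Y$ respectively, and have at most $2^{15t}2^{(s-16)t}=2^{(s-1)t}$ columns. Pad them with zero columns and apply the decomposition for $s-1$, for every $w$. Split terms stay split. Shared terms stay shared, with blocks $\{w\}\times B'$.

Each induction step adds at most $2^{17t}$ terms. It multiplies the sides of the tile by at most $(L\cdot16^{L-1})^{2t}\le2^{10Lt}$. Also, $S$ divides $|\mathcal R_1|$. This gives the stated sizes. The construction uses only tensor products and linear substitutions on arrays of size $D^{O(L)}$, which gives the time bound. ∎

## 4. Hyperclique sums

**Lemma 5.** For every $k\ge1$ there is $\eta_k\in(0,1]$, with $\eta_k\ge k^{-O(k)}$, such that the following holds over every ring $\mathbb Z_q$. Given arrays $f_j(u,v_{-j})$ for $j\in[k]$, where $u\in[S]$ and $v\in[S]^k$, all the values
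$$T(v)=\sum_{u\in[S]}\prod_{j=1}^kf_j(u,v_{-j})$$
can be computed in $O(S^{k+1-\eta_k})$ ring operations.

*Proof.* For $k=1$ all outputs are the same sum, so $\eta_1=1$ works. Let $k\ge2$. Use Section 2 with
$$b=2k+2,\qquad L=b^2,\qquad a=\lceil b^{2k/\eta_{k-1}}\rceil\ge L.$$
Let $V=La^{kL}$ be the number of pairs $(\lambda,u)$. There are $V/L$ points and $V/a^k\le V/L$ lines.

Let $\mathcal M(f_1,\dots,f_k)$ be the left side of (1), viewed as a vector indexed by lines. Identity (1) has the form
$$\mathcal M(f_1,\dots,f_k)=\sum_{\tau=0}^kC_\tau\big(A_{\tau,1}f_1\circ\dots\circ A_{\tau,k}f_k\big)$$
for fixed integer matrices $A_{\tau,j}$ and $C_\tau$. Call the index of the entrywise product the *middle index*.

* For $\tau=0$, the middle index is a point, and $C_0$ sums over each line.
* For $\tau\ge1$, the middle index is a pair $(\lambda,u)$, and $-C_\tau$ sums over $u$. The factor $A_{\tau,\tau}f_\tau=R_\tau$ does not depend on $u_\tau$.

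No $C_\tau$ has more rows than columns. By multilinearity, the $m$th tensor power of $\mathcal M$ satisfies
$$\mathcal M^{\otimes m}(f_1,\dots,f_k)=\sum_{\omega\in\{0,\dots,k\}^m}C_\omega\big(A_{\omega,1}f_1\circ\dots\circ A_{\omega,k}f_k\big),\tag{2}$$
where $C_\omega=\bigotimes_iC_{\omega_i}$ and $A_{\omega,j}=\bigotimes_iA_{\omega_i,j}$.

**A special shape.** Let $W=V^{2m}$. We first solve instances in which the summation variable ranges over $([L]\times U)^m$ and each $v_j$ ranges over $[W]\times(\mathbb Z_a^{L-1})^m$. The product of these $k+1$ range sizes is $W^kV^m$.

Fix the first components $I\in[W]^k$ of $v_1,\dots,v_k$. The outputs for this $I$ are obtained by evaluating $\mathcal M^{\otimes m}$ and then summing over the $m$ directions. The $j$th input of this evaluation depends only on $I_{-j}$.

We claim that each summand $\omega$ of (2) can be evaluated, for all $I$ together, in $O(mW^k(V/b)^m)$ operations.

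First compute the vectors $g_j=A_{\omega,j}f_j$ directly, for all $j$ and $I_{-j}$. Each matrix has at most $V^{2m}$ entries, so this costs $O(W^{k-1}V^{2m})=O(W^k)$. Now there are two cases.

*Case 1: at least $m/2$ letters of $\omega$ are $0$.* The middle index takes at most $V^m/L^{m/2}=(V/b)^m$ values. For each $I$, multiply the $g_j$ entrywise, and then apply $C_\omega$ one tensor factor at a time (Yates's algorithm). The array never grows, so the cost is $O(m(V/b)^m)$ for each $I$.

*Case 2: otherwise, some letter $\tau\ge1$ occurs $\mu\ge m/(2k)$ times.* Write the middle index as $(z,y)$, where $y\in\mathbb Z_a^\mu$ collects the coordinates $u_\tau$ at these $\mu$ places. The remainder $z$ takes at most $V^m/a^\mu$ values. The map $C_\omega$ can be applied by summing over $y$ first, and $g_\tau$ does not depend on $y$. So we first compute
$$g_\tau(I_{-\tau};z)\cdot\sum_y\prod_{j\ne\tau}g_j(I_{-j};z,y)\qquad\text{for all }I,z.\tag{3}$$

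Fix $z$ and $I_\tau$. The sum in (3) is then an instance of the problem for $k-1$, with summation variable $y$ and free variables $(I_j)_{j\ne\tau}$. Cut the range of each free variable into blocks of size $a^\mu$, which divides $W$. By induction, the cost is $O(a^{\mu(1-\eta_{k-1})})$ per output. The total cost of (3) is therefore
$$O\big(W^kV^ma^{-\mu\eta_{k-1}}\big)\le O\big(W^k(V/b)^m\big).$$
For each $I$, the array (3) has at most $V^m/a^\mu\le(V/b)^m$ entries. Apply the rest of $C_\omega$ as in Case 1. This proves the claim.

There are $(k+1)^m=(b/2)^m$ words $\omega$. Hence an instance of the special shape costs $O(m2^{-m}W^kV^m)$.

**General $S$.** We may assume $S\ge V^3$. Take $m=\lfloor\log S/(3\log V)\rfloor$. Every range in the special shape has size at most $V^{3m}\le S$. So we can pad each range $[S]$ with zeros, at most doubling it, and cut the instance into instances of the special shape. The total cost is $O(m2^{-m}S^{k+1})$, and thus $\eta_k=1/(4\log V)$ works.

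Finally, $\log V=O(k^5/\eta_{k-1})$ with an absolute constant. This gives $\eta_k\ge k^{-O(k)}$. ∎

The algorithm is explicit, and its bookkeeping takes polylogarithmic time per ring operation.

## 5. Small lifts for several moduli

**Theorem 6.** For every $H\ge2$ there are an integer $L$ with $2\le L\le2^{H^{O(H)}}$, and a number $\alpha$ with $2^{-H^{O(H)}}\le\alpha\le1/2$, such that the following holds.

Let $t\ge1$ be an integer with $2^t\ge\log N$, and put $S=L^t$. Suppose that $S,D,q_1,\dots,q_H\le N^\alpha$. For each $j\in[H]$ and $u\in[S]$, let $P_j^u$ be a given $N\times N$ matrix of width $D$ over $\mathbb Z_{q_j}$.

Then there are integer matrices $\widetilde P_j^u\equiv P_j^u\pmod{q_j}$, with entries in $[0,Sq_j^2)$, such that the integer matrix
$$T=\sum_{u\in[S]}\widetilde P_1^u\circ\dots\circ\widetilde P_H^u$$
can be computed deterministically in time $\tilde O(N^2S\,2^{-t})$.

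*Proof.* **Parameters.** Let $\eta=\eta_{H+2}$ and $L=2^{\lceil(18H+1)/\eta\rceil}$. Let $\alpha=\alpha_0/(HL)$, where $\alpha_0>0$ is a small absolute constant.

Pad the width to $D'=2^{st}$, using the least possible $s\ge16$. Then $D'\le2^{16t}D\le N^{2\alpha}$, so $s\le\log N\le2^t$. Lemma 4 gives an $S$-decomposition on a tile $\mathcal R\times\mathcal C$ whose number of terms is
$$\Delta\le2^{18t}\le S2^{-t}.$$
For small enough $\alpha_0$, each of $S$, $D'$, $|\mathcal R|^H$ and $|\mathcal C|^H$ is at most $N^{0.01}$, and the decomposition is constructed in time $\tilde O(N)$.

Pad all matrices with zeros so that the row set is $\mathcal R^H\times\mathcal I$ and the column set is $\mathcal C^H\times\mathcal J$, where $S$ divides both $|\mathcal I|$ and $|\mathcal J|$. This at most doubles each side. A matrix position is now a tuple
$$(w_1,\dots,w_H,I,J),\qquad w_j=(x_j,y_j)\in\mathcal R\times\mathcal C.$$

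**The lifts.** We decompose $P_j^u=XY^{\mathsf T}$ along its own coordinate $w_j$. Fixing $x'=(x_{-j},I)$ selects a submatrix $X_{x'}$ of $X$ with row set $\mathcal R$. Fixing $y'=(y_{-j},J)$ selects a submatrix $Y_{y'}$ of $Y$ with row set $\mathcal C$. For each term $\rho$, define an integer matrix by
$$E^u_{j,\rho}(w_1,\dots,w_H,I,J)=\begin{cases}G_{\rho,w_j}(X_{x'},Y_{y'})\bmod q_j&\text{if $\rho$ is shared,}\\[2pt] \big(\phi_{\rho,w_j}(X_{x'})\bmod q_j\big)\big(\psi_{\rho,w_j}(Y_{y'})\bmod q_j\big)&\text{if $\rho$ is split.}\end{cases}$$
Here remainders lie in $[0,q_j)$. Put $\widetilde P_j^u=\sum_\rho E^u_{j,\rho}$. This matrix is congruent to $P_j^u$ modulo $q_j$. Its entries are nonnegative and less than $\Delta q_j^2\le Sq_j^2$.

**Tables.** For the split terms, compute all the values $\phi_{\rho,w}(X_{x'})$ and $\psi_{\rho,w}(Y_{y'})$ modulo $q_j$ directly. Over all $j,u,\rho,w$, this takes time $\tilde O(N^{1.1})$.

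For a shared term, fix $j,u,\rho$ and a block of $\Pi_\rho$. We need the values of one bilinear form on all pairs $(X_{x'},Y_{y'})$. These values form a matrix of width $|\mathcal R|D'\le N^{0.02}$, whose factors can be computed in time $\tilde O(N^{1.04})$. Its sides are at least $N^{0.99}$, and it has $O(N^2/(|\mathcal R||\mathcal C|))$ entries. Coppersmith's theorem computes it in polylogarithmic time per entry.

There are at most $HS\Delta$ choices of $(j,u,\rho)$, each with $|\mathcal R||\mathcal C|/S$ blocks. All the tables therefore cost
$$\tilde O(\Delta N^2)\le\tilde O(N^2S2^{-t}).$$

**Summing the products.** Expanding the lifts gives
$$T=\sum_{\rho_1,\dots,\rho_H}\ \sum_{u\in[S]}E^u_{1,\rho_1}\circ\dots\circ E^u_{H,\rho_H}.$$
Fix $\rho_1,\dots,\rho_H$. Partition the range of each of the $H+2$ coordinates $w_1,\dots,w_H,I,J$ into blocks of size $S$. Use $\Pi_{\rho_j}$ for $w_j$ when $\rho_j$ is shared, and arbitrary partitions otherwise. This cuts the set of positions into boxes of size $S^{H+2}$.

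Inside one box, each factor ignores a coordinate:

* A shared factor $E^u_{j,\rho_j}$ does not depend on $w_j$.
* The product of the $\psi$-parts of the split factors does not depend on $I$.
* The product of the $\phi$-parts of the split factors does not depend on $J$.

Assign the constant array $1$ to each coordinate $w_j$ for which $\rho_j$ is split. The sum over $u$, at all positions of the box, is now an instance of Lemma 5 with $k=H+2$. Its input takes $O(S^{H+2})$ table lookups to write down.

We solve this instance modulo an integer larger than $S\prod_jq_j^2$, of $O(H\log N)$ bits. This gives the exact integer answers, in time $\tilde O(S^{1-\eta})$ per position.

Over all boxes and all tuples $(\rho_1,\dots,\rho_H)$, the time is $\tilde O(\Delta^HN^2S^{1-\eta})$. Since $\Delta^H\le2^{18Ht}$ and $S^\eta\ge2^{(18H+1)t}$, this is $\tilde O(N^2S2^{-t})$. ∎

## 6. Proof of Theorem 1

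The Hamming distance between $x$ and $y$ is the inner product of $(x,\mathbf 1-x)$ and $(\mathbf 1-y,y)$. This transformation doubles $c$, which changes $\gamma_h$ only by a constant factor. It therefore suffices to treat inner products.

### 6.1 Two standard facts

Let $0<K\le d$, and let $F(z)=\sum_{i\le K}a_i\binom zi$ with $a_i\in\mathbb Z_q$. For $x,y\in\{0,1\}^d$,
$$F(\langle x,y\rangle)=\sum_{A\subseteq[d],\ |A|\le K}a_{|A|}\prod_{i\in A}x_i\prod_{i\in A}y_i.\tag{4}$$
So any matrix of such values has width at most $\sum_{i\le K}\binom di\le(3d/K)^K$.

The second fact is a weak form of Fleck's classical congruence.

**Lemma 7.** Let $p$ be prime, let $e\ge1$, and let $b:\mathbb Z\to\mathbb Z$ have period $p$. Write $(\nabla b)(z)=b(z+1)-b(z)$. Then for all integers $z\ge0$,
$$b(z)\equiv\sum_{i<pe}(\nabla^ib)(0)\binom zi\pmod{p^e}.$$

*Proof.* Newton's formula gives $b(z)=\sum_{i\ge0}(\nabla^ib)(0)\binom zi$. Let $\sigma$ be the shift operator. Then $\nabla^p=(\sigma-1)^p\equiv\sigma^p-1\pmod p$, and $(\sigma^p-1)b=0$. Hence $\nabla^pb$ is $p$ times an integer-valued function of period $p$. Iterating shows that $p^e$ divides $\nabla^ib$ for all $i\ge pe$. ∎

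### 6.2 Parameters

Take $L$ and $\alpha$ from Theorem 6 with $H=h+1$, and number the moduli $0,\dots,h$. Set
$$\Lambda=\log\frac c\alpha\ge2,\qquad\beta=\frac\alpha{8\Lambda},\qquad K=\beta\log n,\qquad g=\big\lceil(c/\beta)^{1/h}\big\rceil,$$
$$t=\left\lfloor\frac K{2\cdot10^h\,g\log L}\right\rfloor,\qquad S=L^t.$$
We will obtain running time $O(n^22^{-t}d^{O(1)})$. If $2^t<d$, brute force achieves this. So assume $2^t\ge d$, which implies $t\ge1$.

We have $\log(3c/\beta)=\Lambda+\log(24\Lambda)\le4\Lambda$. The width in (4) is therefore at most
$$(3c/\beta)^K\le n^{\alpha/2}.\tag{5}$$

By Bertrand's postulate, choose a prime $p_j\in(2^{j-1}g,2^jg]$ for each $j\in[h]$. These primes are distinct, and their product $Q$ satisfies $Q\ge g^h\ge d/K$. Also, $p_j\le2^hg\le K\le d\le S$.

Choose a prime $q_0\in(S,2S]$. For $j=1,\dots,h$, let $q_j=p_j^{e_j}$ be the least power of $p_j$ that is at least $q_{j-1}^4$. Induction on $j$ gives
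$$S\prod_{i<j}q_i^3<q_j\qquad(0\le j\le h).\tag{6}$$
Moreover $q_j\le p_jq_{j-1}^4\le q_{j-1}^5$, so $\log q_j\le2\cdot5^h\,t\log L$. By the choice of $t$,
$$p_je_j\le2^hg\log q_j\le K\quad(1\le j\le h),\qquad S<q_0<\dots<q_h\le2^K\le n^{\alpha/2}.\tag{7}$$

### 6.3 Testing one value

Fix $r\in\{0,\dots,d\}$. For $j\in[h]$, let $b_j(z)$ be $1$ if $z\equiv r\pmod{p_j}$ and $0$ otherwise. By Lemma 7 and (7), there is a function $F_j$ of the form used in (4) such that $F_j(z)\equiv b_j(z)\pmod{q_j}$ for all $z\ge0$.

Over the field $\mathbb Z_{q_0}$, define
$$F_0(z)=\prod_{\substack{0\le z'\le d,\ z'\ne r\\ z'\equiv r\ (\mathrm{mod}\ Q)}}\frac{z-z'}{r-z'}.$$
The denominators are invertible because $q_0>d$. The degree is at most $d/Q\le K$, so $F_0$ also has the form used in (4).

The product $b_1(z)\cdots b_h(z)$ is the indicator of $z\equiv r\pmod Q$. Hence, for $0\le z\le d$,
$$F_0(z)\,b_1(z)\cdots b_h(z)\equiv\mathbf 1[z=r]\pmod{q_0}.\tag{8}$$

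### 6.4 The algorithm

Let $N=\lceil n/S\rceil$, so $N\ge\sqrt n$. Divide the database into $N$ groups of $S$ points, and the queries into $S$ batches of $N$ points. Add dummy points where needed, and discard the answers to dummy queries. Let $y_{i,u}$ be the $u$th point of group $i$.

Fix a batch and a value $r$. For $0\le j\le h$ and $u\in[S]$, define an $N\times N$ matrix over $\mathbb Z_{q_j}$ by
$$P_j^u(x,i)=F_j(\langle x,y_{i,u}\rangle),$$
where $x$ ranges over the batch. If $y_{i,u}$ is a dummy, replace column $i$ of $P_0^u$ by zero. This does not increase the width.

By (5) and (7), the widths, the moduli and $S$ are all at most $n^{\alpha/2}\le N^\alpha$. Also $2^t\ge d\ge\log N$. So Theorem 6 applies, and computes
$$T=\sum_u\widetilde P_0^u\circ\dots\circ\widetilde P_h^u.$$

**Claim.** The number of database points in group $i$ whose inner product with $x$ equals $r$ is
$$\Big(\cdots\big((T(x,i)\bmod q_h)\bmod q_{h-1}\big)\cdots\Big)\bmod q_0.$$

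*Proof.* For $0\le j\le h$, define the integer
$$T_j=\sum_{u\in[S]}\ \prod_{l=0}^{j}\widetilde P_l^u(x,i)\prod_{l=j+1}^hb_l(\langle x,y_{i,u}\rangle).$$
Then $T_h=T(x,i)$.

Let $j\ge1$. Since $\widetilde P_j^u(x,i)\equiv b_j(\langle x,y_{i,u}\rangle)\pmod{q_j}$, we have $T_j\equiv T_{j-1}\pmod{q_j}$. The entries of $\widetilde P_l^u$ are nonnegative and less than $Sq_l^2<q_l^3$. So (6) gives
$$0\le T_{j-1}\le S\prod_{l<j}q_l^3<q_j.$$
It follows that $T_{j-1}=T_j\bmod q_j$.

Finally, (8) shows that $T_0$ is congruent modulo $q_0$ to the required count. That count is at most $S<q_0$, so it equals $T_0\bmod q_0$. ∎

Adding these counts over the groups gives the count for each query and each $r$. If the count is positive, we find a witness by scanning one group with a positive count.

### 6.5 Running time

We call Theorem 6 once for each of the $S$ batches and each of the $d+1$ values of $r$. These calls, together with the remainder computations, cost
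$$\tilde O\big(dS\cdot N^2S2^{-t}\big)=\tilde O\big(d\,n^22^{-t}\big).$$
Finding the primes, writing down the factors in (4), and scanning for witnesses cost at most $nS\cdot n^{\alpha/2}d^{O(1)}\le n^{3/2}d^{O(1)}$. This is within $n^22^{-t}d^{O(1)}$, because $2^t\le S\le n^{1/4}$.

It remains to bound $t$ from below. We have $g\le2c^{1/h}/\beta$. We also have $\Lambda\le2(\log c)/\alpha$, so $\beta\ge\alpha^2/(16\log c)$. Therefore
$$\frac{t+1}{\log n}\ \ge\ \frac{\beta^2}{4\cdot10^h\,c^{1/h}\log L}\ \ge\ \frac{\gamma_h}{c^{1/h}\log^2c},\qquad\text{where }\ \gamma_h=\frac{\alpha^4}{2^{10}\,10^h\log L}.$$
The bounds on $\alpha$ and $L$ in Theorem 6 give $\gamma_h\ge2^{-h^{O(h)}}$. This proves Theorem 1. ∎

## 7. Proof of Corollary 2

**Part 1.** Take $h=\lfloor\kappa\log\log c/\log\log\log c\rfloor$ for a small absolute constant $\kappa>0$. For large $c$ this gives $\gamma_h\ge2^{-\sqrt{\log c}}$, and hence
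$$\frac{\gamma_h}{c^{1/h}\log^2c}\ge c^{-O(1/h)}.$$
Halving this saving absorbs the factor $d^{O(1)}$.

**Part 2.** Pad the vectors so that $d\ge2\log n$, and take a constant $h\ge 2$ with $h>A/\xi$. The logarithm of the speedup over $n^2$ is
$$\Omega\big((\log n)^{1-A/h}/(\log\log n)^2\big)-O(\log\log n).$$
We may assume $\xi<1$, and then this exceeds $(\log n)^{1-\xi}$ for large $n$.

**Part 3.** We use the parity sketches of Kushilevitz, Ostrovsky and Rabani [KOR00]. First handle queries at distance $0$ from the database by sorting.

For each $R\in\{1,2,4,\dots\}$ with $R\le d$, map every vector to $O(\varepsilon^{-2}\log n)$ independent random parities of its coordinates. Each parity includes each coordinate independently with probability $(1-\exp(-1/R))/2$. Two vectors at distance $z$ then differ on a given parity with probability
$$\pi(z)=\frac{1-\exp(-z/R)}2.$$
If $R\le z\le2R$ and $z'\ge(1+\varepsilon)z$, then
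$$\pi(z')-\pi(z)\ge\frac{\exp(-2)\,(1-\exp(-\varepsilon))}2>\frac\varepsilon{30}.$$

Assign to each query a scale $R$ such that its nearest neighbor distance lies in $[R,2R]$. Apply Hoeffding's inequality and a union bound over the $n^2$ query–point pairs, each at its query's scale. With high probability, every normalized sketch distance is within $\varepsilon/70$ of its mean. In that event, an exact nearest neighbor among the sketches at the query's scale is a $(1+\varepsilon)$-approximate nearest neighbor.

Run Theorem 1 at every scale, with $c=O(\varepsilon^{-2})$ and a constant $h\ge2$ satisfying $h>2/\xi$. Then $c^{1/h}\log^2c=O(\varepsilon^{-\xi})$. For each query, return the candidate with the smallest true distance. The time is as stated. ∎
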